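\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\def\KK{{\mathbb K}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\mm{{\mathfrak m}}
\def\nn{{\mathfrak n}}
\def\Spec{{\rm Spec}}
\def\Proj{{\rm Proj}}
\def\cone{{\rm cone}}

\begin{document}

\sloppy

\title[An optimal exponent for the multiplication map]
{An optimal exponent for the multiplication map \\ of a multigraded algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{13A02, 14L24, 14M25, 52B20}

\begin{abstract}
Let $u$ be an interior weight and $v$ any weight of a GIT-cone of a
multigraded algebra $A$. Arzhantsev and Hausen proved that
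$A_{ku}A_{kv}=A_{ku+kv}$ for sufficiently divisible $k$.
For regular or toric $A$ and base point free $u,v$, we show that this holds
for every $k\ge d$, where $d$ is the maximal fibre dimension over
$\Spec(A_0)$ of the quotient defined by $v$. The bound is optimal.
The proof also yields the integer decomposition property for lattice
$d$-polytopes with edges of length at least $d$, and for smooth polytopes
without triangular faces.
\end{abstract}

\maketitle

\section{Statement and discussion of the main results}

This note is about the degrees in which the multiplication map of a
multigraded algebra becomes surjective. Throughout, $\KK$ is an algebraically
closed field, $M$ is a lattice, and
$$
A \ = \ \bigoplus_{u\in M} A_u
$$
is a finitely generated commutative $\KK$-algebra without zero divisors.
The degrees of its nonzero components generate the weight cone
$\omega(A)\subseteq \QQ\otimes_\ZZ M$. We write $A_uA_v$ for the image of
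$A_u\otimes_\KK A_v\to A_{u+v}$. Following Arzhantsev and Hausen~\cite{AH},
a pair $u,v\in\omega(A)\cap M$ is {\em generating\/} if, for some $m>0$,
$$
A_{kmu}A_{kmv} \ = \ A_{km(u+v)} \qquad \text{for all } k>0 .
$$
We ask how large $m$ has to be. Our first result shows that one $m$ serves all
generating pairs and, for regular and for toric algebras, gives the optimal
bound in the case treated in~\cite{AH}. Our second result is the statement on
polytopes behind this bound.

The first result needs some notation from~\cite{AH,BeHa}. The torus
$\Spec(\KK[M])$ acts on $X:=\Spec(A)$. For $x\in X$, the degrees of the
homogeneous functions not vanishing at $x$ generate the orbit cone
$\omega(x)$. Intersecting all orbit cones that contain $u$ gives the GIT-cone
$\lambda(u)$. These cones form a finite fan $\Lambda(A)$, and $u$ lies in the
relative interior $\lambda(u)^\circ$. The set of semistable points of $u$ and
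its quotient are
$$
X(u) \ := \ \{x\in X;\; u\in\omega(x)\},
\qquad
Y(u) \ := \ \Proj\Big(\bigoplus_{j\ge 0}A_{ju}\Big).
$$
By~\cite[Thm.~1.1]{AH}, a generating pair lies in a common cone
$\lambda\in\Lambda(A)$, and every pair with $u\in\lambda^\circ$ and
$v\in\lambda$ is generating. No value for $m$ is given there.

We call $u\in\omega(A)\cap M$ {\em free\/} if the functions in $A_u$ have no
common zero on $X(u)$. Every weight has a free multiple. By $d(u)$ we denote
the maximal dimension of a fibre of the projective morphism
$Y(u)\to\Spec(A_0)$. Finally, $A$ is {\em toric\/} if
$A=\KK[\sigma\cap\ZZ^n]$ for a rational polyhedral cone
$\sigma\subseteq\RR^n$ and the grading is given by a homomorphism
$\deg\colon\ZZ^n\to M$.

\begin{theorem}
\label{maina}
Let $A$ be a finitely generated, integral, $M$-graded $\KK$-algebra.
\begin{enumerate}
\item
There is an $m>0$, depending only on $A$, such that
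$A_{mu}A_{mv}=A_{m(u+v)}$ holds for every generating pair $u,v$.
\item
Suppose that $A$ is regular or toric. Let $\lambda\in\Lambda(A)$, let
$u\in\lambda^\circ$ and $v\in\lambda$ be free weights, and set $d:=d(v)$.
Then, for all positive integers $k,l\ge d$, we have
$$
A_{ku}A_{lv} \ = \ A_{ku+lv}.
$$
\item
In the situation of~{\rm (ii)}, the same equation holds for all $l\ge 1$ as
soon as $k>d(d+1)^2/4$.
\end{enumerate}
\end{theorem}

The common bound $d$ in~(ii) cannot be lowered for any $d\ge 2$, not even for
polynomial rings and $u=v$.

\begin{example}
\label{exsharp}
Let $d\ge2$, let $M$ have the basis $b,b_0,\ldots,b_d$, and grade
$A:=\KK[T_0,\ldots,T_d,S_0,\ldots,S_d,U]$ by
$$
\deg(T_i):=b+(d+1)b_i,\quad
\deg(S_i):=-b_i,\quad
\deg(U):=-b-b_0-\cdots-b_d .
$$
A monomial $T^xS^sU^y$ has degree $kb$ if and only if
$$
x_0+\cdots+x_d \ = \ k+y,
\qquad
s_i \ = \ (d+1)x_i-y \quad\text{for } 0\le i\le d.
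$$
For $k>0$, such a monomial is divisible by some $T_iS_i$. Thus the $d+1$
functions $T_iS_i^{d+1}\in A_b$ have no common zero on $X(b)$, which shows
that $b$ is free and $d(b)\le d$. They remain algebraically independent on
$U=0$, so $d(b)=d$. Now $y=1$ forces $x_i\ge1$ for all $i$. Hence a monomial
of degree $kb$ with $y=1$ exists precisely for $k\ge d$. As $2d-2\ge d$, we
obtain $A_{(d-1)b}A_{(d-1)b}\ne A_{(2d-2)b}$.
\end{example}

The next two examples show that there is no bound in terms of $d$ if both
weights may lie on the boundary of $\lambda$, or if $A$ is merely normal.

\begin{example}
For $N\ge 1$, consider the lattice polygons
$$
P \ := \ [0,1]^2,
\qquad
Q \ := \ [0,(0,1)]+[0,(-1,N)].
$$
The Cox ring $A$ of the toric surface of $P+Q$ is a $\ZZ^4$-graded polynomial
ring in six variables. The classes $u,v$ of $P,Q$ are free, and
$d(u)=d(v)=2$. The monomials of degree $ku$, $kv$ and $k(u+v)$ correspond to
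the lattice points of $kP$, $kQ$ and $k(P+Q)$. The last polygon consists of
the points
$$
(i-j,\,Nj+t),\qquad 0\le i,j\le k,\quad 0\le t\le 2k,
$$
and the sums of a lattice point of $kP$ and one of $kQ$ are those with
$i,j,t\in\ZZ$. For a fixed integer $i-j$, the parameter $j$ runs through an
interval with integral end points, which is $[0,k]$ for $i-j=0$. So
$A_{ku}A_{kv}=A_{k(u+v)}$ holds if and only if $2k+1\ge N$. The pair $u,v$ is
generating, but the least admissible $k$ grows with $N$.
\end{example}

\begin{example}
Let ${\rm char}(\KK)\ne2$, let $f(x,y)$ be a squarefree form of degree $2N$,
and grade the normal algebra $A:=\KK[x,y,z]/\langle z^2-f\rangle$ by
$\deg(x)=\deg(y)=1$ and $\deg(z)=N$. The weight $1$ is free and $d(1)=1$. For
$N/2\le k<N$, the element $x^{2k-N}z\in A_{2k}$ does not lie in $A_kA_k$.
\end{example}

\begin{remark}
For arbitrary $A$, one gets an explicit exponent from a presentation. Let $A$
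have homogeneous generators whose degrees $w_1,\ldots,w_r$ generate
$M=\ZZ^s$, and let $\delta$ be the least common multiple of the nonzero
maximal minors of $(w_1,\ldots,w_r)$. Let $u,v\in\omega(A)\cap M$, and suppose
that each $\cone(w_i;\;i\in I)$ containing $u$ also contains $v$. By Cramer's
rule, $\delta u$ and $\delta v$ are free for the polynomial ring mapping onto
$A$. Applying Theorem~\ref{maina}~(ii) to that ring gives
$A_{k\delta u}A_{l\delta v}=A_{k\delta u+l\delta v}$ for all positive
$k,l\ge r-s$.
\end{remark}

We turn to the second result. An edge $[a,a+ce]$ of a rational polytope, with
$e\in\ZZ^n$ primitive and $c>0$, has {\em length\/} $c$. A lattice polytope is
{\em smooth\/} if its toric variety is smooth.

\begin{theorem}
\label{mainb}
Let $P\subseteq\RR^n$ be a rational polytope and $Q\subseteq\RR^n$ a lattice
polytope of dimension at most $d$. Suppose that the normal fan of $P$ refines
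that of $Q$ and that one of the following conditions holds.
\begin{enumerate}
\item
All edges of $P$ and of $Q$ have length at least $d$.
\item
All edges of $P$ have length greater than $d(d+1)^2/4$.
\item
$P$ and $Q$ are smooth lattice polytopes with the same normal fan, and in both
of them every face that is an $r$-simplex has edges of length at least $r$.
\end{enumerate}
Then $P+Q=P+(Q\cap\ZZ^n)$. In particular,
$$
(P+Q)\cap\ZZ^n \ = \ (P\cap\ZZ^n)+(Q\cap\ZZ^n).
$$
\end{theorem}

The bound on $P$ in~(i) is sharp. Indeed, let $\Delta\subseteq\RR^d$ be the
standard simplex, $Q=d\Delta$ and $P=(d-\varepsilon)\Delta$ with
$0<\varepsilon<1$. For $0<\delta<\varepsilon/d$, the point
$(1-\delta,\ldots,1-\delta)$ lies in $P+Q$ but not in $P+(Q\cap\ZZ^d)$.

A lattice polytope $P$ has the {\em integer decomposition property\/} if, for
all $k\ge1$, every lattice point of $kP$ is a sum of $k$ lattice points of
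$P$. Applying Theorem~\ref{mainb} to the pairs $kP,P$ gives the following.

\begin{corollary}
\label{idp}
A lattice polytope $P$ of dimension $d$ has the integer decomposition property
in each of the following cases.
\begin{enumerate}
\item
All edges of $P$ have length at least $d$.
\item
$P$ is smooth, and every face of $P$ that is an $r$-simplex has edges of
length at least $r$. This includes all smooth polytopes without triangular
faces.
\end{enumerate}
\end{corollary}

\begin{remark}
For multiples of a single lattice $d$-polytope, the factor $d-1$ is
classical~\cite{EW,BGT}. For lattice polygons with refining normal fans, the
last equation of Theorem~\ref{mainb} needs no condition on the
edges~\cite{Fa,HNPS}. In higher dimension, Arzhantsev~\cite{Ar} deduced it
from~\cite{AH} for unspecified multiples of $P$ and $Q$. Haase and
Hofmann~\cite{HaHo} proved it when each edge of $P$ is at least $d$ times as
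long as the corresponding edge of $Q$, a condition that is not uniform in $Q$.
The equation $P+Q=P+(Q\cap\ZZ^n)$ is their convex-normality of a pair, a
notion that goes back to Gubeladze~\cite{Gu}. When $P$ and $Q$ are both
$d$-fold multiples of lattice $d$-polytopes, it can also be derived from the
theorem of Dobbins~\cite{Do} that each point of a $d$-polytope is the
barycentre of $d$ points on its edges.

Corollary~\ref{idp}~(i) was proved with $4d(d+1)$ in place of $d$
in~\cite{Gu}, and with $2d(d+1)$ in~\cite{HaHo}. For $d\ge3$, it fails with
$d-2$, see~\cite{EW}. The value $d-1$ is conjectured in~\cite{SWZ}.
\end{remark}

\begin{remark}
Oda~\cite{Od} asked whether
$\Gamma(V,L)\otimes\Gamma(V,L')\to\Gamma(V,L\otimes L')$ is surjective for $L$
ample and $L'$ nef on a smooth projective toric variety $V$. This is known for
surfaces~\cite{Fa} and for combinatorial products of simplices,
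see~\cite{CLL} and the references there. For powers of one ample bundle on a
threefold, see~\cite{CL}. Theorem~\ref{mainb}~(iii) gives a positive answer
in every dimension if $L$ and $L'$ are ample and $V$ contains no invariant
$\PP^2$.

We do not settle Oda's question in general. Nor do we know whether $d$ may be
replaced by $d-1$ in Corollary~\ref{idp}~(i), or in Theorem~\ref{maina}~(ii)
under the extra assumption $A_0=\KK$. The cubic bound in
Theorems~\ref{maina}~(iii) and~\ref{mainb}~(ii) is not claimed to be optimal.
\end{remark}

\section{Proof of the main results}

We first treat polytopes and then pass to algebras. For a polyhedron $P$ and a
linear form $\varphi$, let $P^\varphi$ be the face on which $\varphi$ is
maximal, so that $(P+Q)^\varphi=P^\varphi+Q^\varphi$. If the normal fan of $P$
refines that of $Q$, then the same is true for $P^\varphi$ and $Q^\varphi$,
and every edge of $Q^\varphi$ is parallel to an edge of $P^\varphi$. A
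{\em box\/} is a sum $[0,e_1]+\cdots+[0,e_g]$ with linearly independent
lattice vectors $e_j$; for $g=0$ this is $\{0\}$.

Every translate of a full-dimensional box contains a lattice point. Our first
step is that this property survives convex Minkowski combinations. Closely
related statements have appeared for zonotopes with generators in general
position~\cite[Thm.~4]{ABD} and, for weighted spanning trees of graphs,
in~\cite{Ja}. We give a proof by the standard method of producing sections
from an isolated point of a multiplier scheme, see~\cite[Chap.~9, 10]{La}.

\begin{proposition}
\label{boxes}
Let $\Pi_1,\ldots,\Pi_s\subseteq\RR^g$ be boxes of dimension $g$, and let
$t_1,\ldots,t_s\ge0$ have sum one. Then every translate
$c+t_1\Pi_1+\cdots+t_s\Pi_s$ contains a point of $\ZZ^g$.
\end{proposition}

\begin{proof}
We may assume $g\ge1$. Choose a smooth projective toric variety $V$ over $\CC$
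with character lattice $\ZZ^g$ whose fan refines the normal fans of all
$\Pi_i$. Let $H$ be a very ample invariant divisor on $V$ with polytope
$\Delta$. It suffices to find a lattice point in
$$
R \ := \ c+(1-\varepsilon)\sum_i t_i\Pi_i+\varepsilon(g+1)\Delta
$$
whenever $c$, the $t_i$ and $0<\varepsilon<1$ are rational. Indeed,
approximating the given data and letting $\varepsilon\to0$ then produces a
bounded sequence of lattice points, and a constant subsequence gives the
required point.

Let $\rho$ run through the primitive ray generators of the fan, and let
$D_\rho$ be the corresponding prime divisors. For a rational polytope $F$, set
$$
a_\rho(F) \ := \ -\min_{x\in F}\langle\rho,x\rangle,
\qquad
D(F) \ := \ \sum_\rho a_\rho(F)D_\rho .
$$
Then $D(F)$ is Minkowski linear in $F$, and $D(\{c\})$ is $\QQ$-linearly
trivial. Put $D:=D(R)$, and let $o$ be the unit element of the torus in $V$.

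For $\Pi_i=\sum_j[0,e_{ij}]$, all exponents of the Laurent polynomial
$f_i:=\prod_j(\chi^{e_{ij}}-1)$ lie in $\Pi_i$. So
$E_i:={\rm div}(f_i)+D(\Pi_i)$ is effective. The $g$ factors of $f_i$ are
local coordinates at $o$. Hence $E_i$ is log canonical near $o$ and has
multiplicity $g$ at $o$. Log discrepancies are affine functions of the
divisor, so $E:=\sum t_iE_i$ has the same two properties.

Next, take general divisors $H_0,\ldots,H_g\in|H|$ through $o$. By Bertini's
theorem, their sum has simple normal crossings on $V\setminus\{o\}$. Thus
$G:=\frac{g}{g+1}\sum H_j$ is klt on $V\setminus\{o\}$ and has multiplicity at
least $g$ at $o$. Consider the effective $\QQ$-divisor
$$
\Theta \ := \ (1-\varepsilon)E+\varepsilon G+(\lceil D\rceil-D).
$$
Its last summand does not meet the torus. Therefore $\Theta$ is klt on a
punctured neighbourhood of $o$, and its multiplicity at $o$ is at least
$g=\dim(V)$. By~\cite[Prop.~9.3.2]{La}, the multiplier ideal
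$\mathcal{J}(\Theta)$ is nontrivial at $o$. So $o$ is an isolated point of its
zero scheme. Moreover,
$$
\lceil D\rceil-\Theta \ = \ D-(1-\varepsilon)E-\varepsilon G
\ \sim_\QQ \ \varepsilon H
$$
is ample. Nadel's vanishing theorem~\cite[Thm.~9.4.8]{La} gives
$$
H^1\big(V,\mathcal{O}_V(K_V+\lceil D\rceil)\otimes\mathcal{J}(\Theta)\big)
\ = \ 0 .
$$
Consequently, $K_V+\lceil D\rceil$ has a global section that does not vanish
at $o$. Since $K_V=-\sum D_\rho$, there is then an $x\in\ZZ^g$ with
$$
\langle\rho,x\rangle \ \ge \ 1-\lceil a_\rho(R)\rceil \ > \ -a_\rho(R)
\qquad\text{for all }\rho .
$$
The fan of $V$ refines the normal fan of $R$, so $x\in R$.
\end{proof}

The second tool is a covering criterion in the spirit of the
Knaster--Kuratowski--Mazurkiewicz lemma.

\begin{proposition}
\label{cover}
Let $P,Q\subseteq\RR^n$ be polytopes and $\mathcal{T}$ a triangulation of $Q$.
For each vertex $a$ of $\mathcal{T}$, let $Y_a\subseteq\RR^n$ be a closed
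convex set. Suppose that for every linear form $\varphi$ and every simplex
$\tau\in\mathcal{T}$ contained in $Q^\varphi$, the sets $Y_a$, where $a$ is a
vertex of $\tau$, have a common point in $P^\varphi+Q^\varphi$. Then the sets
$Y_a$ cover $P+Q$.
\end{proposition}

\begin{proof}
Assume that $z\in P+Q$ lies in no $Y_a$. Choose linear forms $\varphi_a$ with
$\varphi_a(y)<\varphi_a(z)$ for all $y\in Y_a$. Extend $a\mapsto\varphi_a$ to
a map $q\mapsto\varphi_q$ on $Q$ that is affine on each simplex. Identify
linear forms with vectors by means of the scalar product, and let
$\pi\colon\RR^n\to Q$ be the nearest point map. By Brouwer's theorem, some
$q\in Q$ satisfies $q=\pi(q+\varphi_q)$. With $\varphi:=\varphi_q$, this says
$q\in Q^\varphi$.

The simplex $\tau$ having $q$ in its relative interior is then contained in
$Q^\varphi$. Let $y\in(P+Q)^\varphi$ be a common point of the corresponding
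sets $Y_a$. Since $\varphi$ is a convex combination of the corresponding forms
$\varphi_a$, we get $\varphi(y)<\varphi(z)$. But $y$ maximizes $\varphi$ on
$P+Q$, a contradiction.
\end{proof}

Together, the two propositions reduce the covering problem to a condition at
the vertices. A {\em corner\/} of a lattice polytope at a vertex $w$ is a box
spanned by linearly independent primitive vectors that point from $w$ along
edges.

\begin{proposition}
\label{corners}
Let $P\subseteq\RR^n$ be a polytope and $Q\subseteq\RR^n$ a lattice polytope.
Suppose that for every linear form $\varphi$ and every corner $\Pi$ of
$Q^\varphi$ at a vertex $w$, we have $w+\Pi\subseteq Q$, and $P^\varphi$
contains a translate of $\Pi$. Then $P+Q=P+(Q\cap\ZZ^n)$.
\end{proposition}

\begin{proof}
Let $G$ be a face of $Q$, and let $\Pi_1,\ldots,\Pi_s$ be all corners of $G$
of dimension $\dim(G)$. Define $Y_G$ to be the set of all $z\in\RR^n$ such
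that
$$
c+t_1\Pi_1+\cdots+t_s\Pi_s \ \subseteq \ G\cap(z-P)
$$
for some $c\in\RR^n$ and some $t_i\ge0$ with sum one. The triples $(z,c,t)$
satisfying this condition form a compact convex set. Hence $Y_G$ is compact
and convex. For $z\in Y_G$, Proposition~\ref{boxes}, applied in the affine
hull of the lattice polytope $G$, provides a lattice point in $G\cap(z-P)$.
Thus $Y_G\subseteq P+(Q\cap\ZZ^n)$, and it remains to show that the sets $Y_G$
cover $P+Q$.

We apply Proposition~\ref{cover} to the barycentric subdivision of $Q$,
attaching $Y_G$ to the barycentre of $G$. A simplex in $Q^\varphi$ corresponds
to a chain of faces $G_0\subset\cdots\subset G_r\subseteq Q^\varphi$. Fix a
vertex $w$ of $G_0$. The edges of $G_j$ at $w$ span the linear space parallel
to $G_j$. By successively extending a basis, we thus find corners
$$
\Pi^{(0)} \ \subseteq \ \cdots \ \subseteq \ \Pi^{(r)},
$$
where $\Pi^{(j)}$ is a corner of $G_j$ at $w$ of dimension $\dim(G_j)$. The
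set $w+\Pi^{(j)}$ lies in $Q$ and in the affine hull of $G_j$, hence in $G_j$.
As boxes are centrally symmetric, there is a point $p$ with
$p-\Pi^{(r)}\subseteq P^\varphi$. Then $y:=p+w$ lies in $P^\varphi+Q^\varphi$,
and
$$
w+\Pi^{(j)} \ \subseteq \ G_j\cap(y-P)
\qquad\text{for } 0\le j\le r.
$$
So $y$ belongs to all $Y_{G_j}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainb}]
We may assume $\dim(Q)\ge1$. By an edge vector we mean a primitive lattice
vector parallel to an edge. Suppose that all edges of $P$ have length at least
$c>0$. Then $P^\varphi$ contains a translate of $[0,ce]$ for every edge vector
$e$ of $Q^\varphi$. Taking a convex combination of such segments, we obtain:
\begin{itemize}
\item[$(*)$]
If $e_1,e_2,\ldots$ are edge vectors of $Q^\varphi$ and $t_j\ge0$ satisfy
$\sum t_j\le c$, then $P^\varphi$ contains a translate of $\sum t_j[0,e_j]$.
\end{itemize}

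Assume~(i). Let $\Pi$ be a corner of $Q^\varphi$ at $w$, spanned by
$e_1,\ldots,e_g$. We have $g\le d$ and $w+de_j\in Q$ for all $j$, so
$w+\Pi\subseteq Q$ by convexity. By~$(*)$, the face $P^\varphi$ contains a
translate of $\Pi$. Thus Proposition~\ref{corners} applies.

Assume~(ii). For a face $G$ of $Q$ and a vector $y$ parallel to $G$, let
$\|y\|_G$ be the minimum of $\sum|s_j|$ over all representations
$y=\sum s_je_j$ by edge vectors of $G$. This is a norm, and
$\|y\|_G\le\|y\|_{G'}$ if $y$ is parallel to a face $G'$ of $G$. We claim that
for every $q\in G$ there is an $x\in G\cap\ZZ^n$ with
$$
\|x-q\|_G \ \le \ g(g+1)/4,
\qquad\text{where } g:=\dim(G).
$$
This is clear for $g=0$. For $g>0$, rounding the coordinates of $q$ with
respect to a vertex and a basis of edge vectors gives a lattice point $x'$ in
the affine hull of $G$ with $\|x'-q\|_G\le g/2$. If $x'\notin G$, then the
segment $[q,x']$ meets a facet of $G$. Induction, applied to a point of
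intersection, gives the bound $g/2+(g-1)g/4=g(g+1)/4$.

Put $c_0:=d(d+1)/4$, and choose $\varepsilon>0$ such that all edges of $P$
have length at least $c:=(d+1)(c_0+\varepsilon)$. Triangulate $Q$ so finely
that each simplex contained in a face $G$ has diameter at most $\varepsilon$
for $\|\cdot\|_G$. For a vertex $a$ of the triangulation, apply the claim to
the smallest face of $Q$ containing $a$. Call the resulting lattice point
$x_a$, and set $Y_a:=x_a+P$.

Let $a_0,\ldots,a_r$ be the vertices of a simplex in $G:=Q^\varphi$. Then
$r\le d$ and $\|x_{a_i}-a_0\|_G\le c_0+\varepsilon$ for all $i$. Adding up
$r+1$ zonotopes, one for each $i$, we find a zonotope $Z=\sum t_j[0,e_j]$ with
edge vectors $e_j$ of $G$ and $\sum t_j\le c$ that contains all
$x_{a_i}-a_0$. By~$(*)$, there is a $p$ with $p-Z\subseteq P^\varphi$. The
point $p+a_0$ lies in $P^\varphi+Q^\varphi$ and in every $Y_{a_i}$. Now
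Proposition~\ref{cover} gives the assertion.

Assume~(iii). We may take $P$ and $Q$ to be of dimension $n$. Let $V$ be the
smooth complex toric variety of their normal fan, and let $L$ be the ample
divisor of $Q$. We use Reid's description of the extremal rays,
see~\cite[Sec.~2]{Re} and~\cite[Sec.~2]{Ca}. Each extremal ray of the cone of
curves of $V$ is generated by an invariant line $C$ in an invariant subvariety
isomorphic to $\PP^r$, $r\ge1$, with the following property. There are $r+1$
invariant prime divisors with empty intersection that have degree one on $C$,
and all other invariant prime divisors have degree at most zero on $C$. The
subvariety $\PP^r$ corresponds to a face of $Q$ that is an $r$-simplex with
edges of length $L\cdot C$. Thus $L\cdot C\ge r$.

Let $w$ be a vertex of $Q$ with primitive vectors $e_1,\ldots,e_n$ pointing
along its edges. Let $D_i$ be the divisor of the facet through $w$ that is not
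parallel to $e_i$. Since $D_1,\ldots,D_n$ have a common point, at most $r$ of
them have positive degree on a curve $C$ as above. Hence
$L-\sum_{i\in I}D_i$ is nef, and so base point free, for every
$I\subseteq\{1,\ldots,n\}$. Its polytope therefore contains the point
$w+\sum_{i\in I}e_i$, which represents this divisor on the affine chart of
$w$. As that polytope lies in $Q$, we get $w+\Pi\subseteq Q$ for every corner
$\Pi$ of $Q$ at $w$. The same argument works for $P$. If $\Pi$ is a corner of
$Q^\varphi$ at $w$, then it is also a corner of $P^\varphi$ at the
corresponding vertex $p$, and hence $p+\Pi\subseteq P^\varphi$. Again
Proposition~\ref{corners} applies.
\end{proof}

We come to algebras. Call a toric algebra $B=\KK[\sigma\cap\ZZ^n]$
{\em pointed\/} if the cone $\sigma\cap\ker(\deg)$ contains no line. Here
$\deg$ is extended linearly to $\RR^n$. In this case, the nonconstant
monomials of degree zero span a maximal ideal $\nn\subseteq B_0$.

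\begin{proposition}
\label{toric}
Let $A$ be a finitely generated, integral, $M$-graded $\KK$-algebra, and let
$u,v,d,k,l$ be as in Theorem~\ref{maina}~{\rm (ii)} or~{\rm (iii)}. Let $B$ be
a pointed toric $M$-graded algebra such that $A/\mm A\cong B/\nn B$ as graded
algebras for some maximal ideal $\mm\subseteq A_0$. Then
$B_{ku}B_{lv}=B_{ku+lv}$.
\end{proposition}

\begin{proof}
The monomials in $B_w$ correspond to the lattice points of
$\Delta_w:=\sigma\cap\deg^{-1}(w)$. As $u$ is free, $A_u$ is a nonzero,
finitely generated, torsion free $A_0$-module. Thus $A_u\ne\mm A_u$, and
$\Delta_u$ is nonempty. The same holds for $\Delta_v$. All nonempty $\Delta_w$
have the tail cone $\sigma\cap\ker(\deg)$, and hence have vertices.

Call a face $\tau$ of $\sigma$ {\em null\/} if $\tau\cap\ker(\deg)=\{0\}$. The
bounded faces of $\Delta_w$ are the nonempty sets $\tau\cap\Delta_w$ with
$\tau$ null. For a null face $\tau$, the algebra $\KK[\tau\cap\ZZ^n]$ is a
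graded quotient of $B/\nn B$, and so of $A/\mm A$. Sending all its monomials
to $1$ defines a point $x_\tau\in X$. Some $f\in A_w$ is nonzero at $x_\tau$
if and only if $\tau\cap\Delta_w$ contains a lattice point. Passing to
multiples of $w$, we see that $x_\tau\in X(w)$ if and only if $\tau$ meets
$\Delta_w$. This has three consequences.
\begin{itemize}
\item[(a)]
The vertices of $\Delta_u$ and $\Delta_v$ are lattice points, because $u$ and
$v$ are free.
\item[(b)]
A null face meeting $\Delta_u$ also meets $\Delta_v$, because $v\in\lambda(u)$
implies $X(u)\subseteq X(v)$.
\item[(c)]
Every bounded face $G=\tau\cap\Delta_v$ has dimension at most $d$. Indeed,
$\Proj(\bigoplus_j\KK[\tau\cap\ZZ^n]_{jv})$ has dimension $\dim(G)$ and is a
closed subscheme of the fibre of $Y(v)$ over $\mm$.
\end{itemize}

Let $p$ be a vertex of $\Delta_u$. The smallest face $\tau$ of $\sigma$
containing $p$ is null, so by~(b) there is a $q\in\tau\cap\Delta_v$. Let
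$\varphi$ be a linear form whose maximum on $\Delta_u$ is attained at $p$. By
linear programming duality, $\varphi=\eta\circ\deg-\psi$ with linear forms
$\eta,\psi$ such that $\psi\ge0$ on $\sigma$ and $\psi(p)=0$. Then $\psi$
vanishes on $\tau$. So $\varphi$ attains its maximum on $\Delta_v$ at $q$, and
its maximum on $\Delta_{ku+lv}$ at $kp+lq$. Set $P:=k\Delta_u$ and
$Q:=l\Delta_v$. We have shown that the normal fan of $P$ refines that of $Q$.
Comparing support functions, we also get $P+Q=\Delta_{ku+lv}$.

Now let $z$ be a lattice point of $P+Q$. Write $z=z'+z''$, with $z'$ in a
bounded face $P^\varphi+Q^\varphi$ and $z''$ in the tail cone. By~(a), the
polytopes $P^\varphi$ and $Q^\varphi$ are lattice polytopes with edges of
length at least $k$ and $l$, respectively. By~(c), we have
$\dim(Q^\varphi)\le d$. Theorem~\ref{mainb}~(i) or~(ii) gives an
$x\in Q^\varphi\cap\ZZ^n$ with $z'-x\in P^\varphi$. Then $z-x$ is a lattice
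point of $P$, and $\chi^z=\chi^{z-x}\chi^x$ lies in $B_{ku}B_{lv}$.
\end{proof}

Regular algebras are reduced to this situation by a formal version of Luna's
slice theorem. We include a proof that is valid in all characteristics.

\begin{proposition}
\label{slice}
Let $A$ be a regular, finitely generated, integral, $M$-graded $\KK$-algebra,
and let $\mm\subseteq A_0$ be a maximal ideal. Then there is a pointed toric
$M$-graded algebra $B$ with $A/\mm A\cong B/\nn B$ as graded algebras.
\end{proposition}

\begin{proof}
Let $I$ be maximal among the proper homogeneous ideals of $A$ containing
$\mm$. In $A/I$, every nonzero homogeneous element is invertible, and the
component of degree zero is $\KK$. Hence $A/I\cong\KK[M']$ for a subgroup
$M'\subseteq M$, and the graded $A/I$-module $I/I^2$ is free with a
homogeneous basis $g_1,\ldots,g_r$. Set
$$
B \ := \ \KK[M'][T_1,\ldots,T_r],
\qquad
\deg(T_i) \ := \ \deg(g_i),
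\qquad
J \ := \ \langle T_1,\ldots,T_r\rangle .
$$
Then $B$ is pointed toric, and we have $\nn=J\cap B_0$ and $\mm=I\cap A_0$.

Every homogeneous element of $A\setminus I$ divides an element of
$A_0\setminus\mm$, so it is a unit in $A':=A\otimes_{A_0}(A_0)_\mm$. Choosing
homogeneous lifts of a basis of $M'$ and of the $g_i$ therefore defines a
graded homomorphism $B\to A'$. Since $A$ and $A/I$ are regular,
$\bigoplus_j I^j/I^{j+1}$ is the symmetric algebra of $I/I^2$. Thus we obtain
compatible graded isomorphisms $B/J^j\to A/I^j$. They map the image of $\nn$
onto the image of $\mm$, and so they induce isomorphisms
$$
B/(\nn B+J^j) \ \cong \ A/(\mm A+I^j)
\qquad\text{for all } j\ge1.
$$

It remains to see that, in any fixed degree, $I^j$ is contained in $\mm A$ and
$J^j$ in $\nn B$ for large $j$. Let $\bar I$ be the image of $I$ in $A/\mm A$.
By Krull's intersection theorem, the homogeneous ideal $N:=\bigcap_j\bar I^j$
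satisfies $\bar IN=N$. As $\bar I$ is zero in degree zero, each member of a
system of homogeneous generators of $N$ is a combination of the other members.
Hence $N=0$. The homogeneous components of $A/\mm A$ are of finite dimension,
so each of them meets $\bar I^j$ trivially for large $j$. The same argument
applies to $J$ and $B/\nn B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{maina}]
We begin with~(ii) and~(iii). Let $A$ be toric. Splitting off the lattice $L$
of invertible monomials of degree zero gives $A=\KK[L]\otimes_\KK B$ with a
pointed toric algebra $B$. Let $\mm$ be generated by $\nn$ and by the elements
$\chi^a-1$, where $a\in L$. Then Proposition~\ref{toric} gives the assertion
for $B$, and hence for $A$. If $A$ is regular, then Propositions~\ref{toric}
and~\ref{slice} show
$$
A_{ku+lv} \ = \ A_{ku}A_{lv}+\mm A_{ku+lv}
$$
for every maximal ideal $\mm\subseteq A_0$. Since $A_{ku+lv}$ is a finitely
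generated $A_0$-module, Nakayama's lemma gives the assertion.

We prove~(i). By~\cite[Thm.~1.1]{AH}, every generating pair lies in one of the
finitely many cones $\lambda\in\Lambda(A)$. So it suffices to fix $\lambda$
and to show that every sufficiently divisible $m$ works for the generating
pairs in $\Gamma:=(\lambda\cap M)\times(\lambda\cap M)$. Consider the algebras
$$
R \ := \ \bigoplus_{(u,v)\in\Gamma}A_uA_v
\quad\subseteq\quad
R' \ := \ \bigoplus_{(u,v)\in\Gamma}A_{u+v},
$$
graded by $M\times M$. Both are finitely generated by Gordan's lemma. Let
$(u,v)\in\Gamma$. By~\cite[Prop.~2.1]{AH}, the ideal generated by the spaces
$A_{ju}A_{jv}$, $j>0$, in $\bigoplus_{j\ge0}A_{j(u+v)}$ has the irrelevant
ideal as its radical. By the graded Nakayama lemma, the latter algebra is thus
finite over $\bigoplus_{j\ge0}A_{ju}A_{jv}$. Hence all homogeneous elements of
$R'$ are integral over $R$, and $N:=R'/R$ is a finitely generated graded
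$R$-module.

The module $N$ has a finite graded filtration whose quotients are shifts of
modules $R/\mathfrak{p}_i$, with homogeneous prime ideals $\mathfrak{p}_i$.
The degrees of the nonzero components of the domain $R/\mathfrak{p}_i$ form a
finitely generated monoid $\Gamma_i$. Therefore
$$
\{\gamma\in M\times M;\; N_\gamma\ne0\} \ = \ \bigcup_i\,(\gamma_i+\Gamma_i)
$$
with finitely many $\gamma_i\in M\times M$. Describe each $\cone(\Gamma_i)$ by
finitely many inequalities $\varphi_{ij}\ge0$ with integral linear forms
$\varphi_{ij}$. Every sufficiently divisible $m>0$ satisfies
$m>|\varphi_{ij}(\gamma_i)|$ for all $i,j$. By Gordan's lemma, it also
multiplies all lattice points of $\cone(\Gamma_i)$ into $\Gamma_i$, for all
$i$. Fix such an $m$.

Suppose that $N_{m\gamma}\ne0$ for some $\gamma=(u,v)\in\Gamma$, say
$m\gamma\in\gamma_i+\Gamma_i$. Then
$m\varphi_{ij}(\gamma)\ge\varphi_{ij}(\gamma_i)>-m$, and so
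$\varphi_{ij}(\gamma)\ge0$ for all $j$. This implies $m\gamma\in\Gamma_i$.
Hence $km\gamma\in\gamma_i+\Gamma_i$ and $N_{km\gamma}\ne0$ for all $k\ge1$,
which shows that the pair $u,v$ is not generating. Thus every generating pair
in $\Gamma$ satisfies $A_{mu}A_{mv}=A_{m(u+v)}$.
\end{proof}

\end{document}
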